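\documentclass[10pt, a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bsig}{\bar{\sigma}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}

\title{Hyper-K\"ahler orbifolds and their second Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a reverse Hodge index inequality for the second Chern class of a compact orbifold with restricted holonomy $\Sp(n)$. It is an equality for fourfolds of $\mathrm{K}3^{[2]}$-type. It implies that the second Betti number of any primitive symplectic orbifold of dimension $2n$ is at most $2n^2+5n+5$. From the case of equality we deduce that a smooth symplectic surface $S$ in a fourfold of $\mathrm{K}3^{[2]}$-type induces a similitude of transcendental Hodge structures, with multiplier $[S]^2/6$.
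\end{abstract}

\maketitle

\section{Introduction}

Finite quotients and their partial resolutions are the main source of compact symplectic orbifolds. In \cite{Flo}, Floccari shows that a sixfold $K$ of generalized Kummer type has a quotient $K/G$ which is singular along $16$ fourfolds, and that blowing them up gives a manifold of $\mathrm{K}3^{[3]}$-type; see also \cite{FF}. Blowing up one component at a time, one passes through orbifolds whose second Betti number grows from $7$ to $23$. This number governs the dimension of the moduli space and that of the Kuga--Satake variety, and it is natural to ask how large it can become.

In dimension $4$ one has $b_2\leq 23$. This is due to Guan \cite{Guan} for manifolds and to Fu--Menet \cite{FM} for orbifolds with isolated singularities. A sharp bound for smooth sixfolds is the subject of \cite{FWWZ}. For manifolds of any given dimension, $b_2$ is bounded by the finiteness theorem of Engel--Mauri \cite{EM}. Beckmann and Song \cite{BS} bound $b_2$ in terms of the Riemann--Roch polynomial, under a conjectural positivity of the fourth Chern character, and they consider orbifolds as well. We give here an explicit and unconditional bound for orbifolds of every dimension.

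By a \emph{primitive symplectic orbifold} we mean a compact connected K\"ahler orbifold $X$ such that $H^1(X,\mathcal{O}_X)=0$ and $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Singularities in codimension $2$ are allowed. We say that $X$ has \emph{full holonomy} if it carries a K\"ahler metric with restricted holonomy group $\Sp(n)$, where $2n=\dim X$. Irreducible hyper-K\"ahler manifolds and their finite symplectic quotients have full holonomy. Chern classes and integrals are always taken in the orbifold sense.

\begin{theorem}\label{thm:main}
Let $X$ be a primitive symplectic orbifold of dimension $2n\geq 4$ with full holonomy, and set $N=(2n+1)(n+3)$. For any K\"ahler class $\omega$ we have
\[
\Bigl(\int_X c_2^2\,\omega^{2n-4}\Bigr)\Bigl(\int_X\omega^{2n}\Bigr)\ \leq\ \frac{2n-1}{2n-3}\cdot\frac{N-2}{N}\,\Bigl(\int_X c_2\,\omega^{2n-2}\Bigr)^2 .
\]
Equality holds if $X$ is of $\mathrm{K}3^{[2]}$-type.
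\end{theorem}

Guan observed that the Hodge--Riemann relations bound the same ratio from \emph{below}, by a quantity which increases with $b_2$. Comparing the two bounds gives the following.

\begin{theorem}\label{thm:betti}
Let $X$ be a primitive symplectic orbifold of dimension $2n\geq 4$. Then
\[
b_2(X)\leq 2n^2+5n+5.
\]
\end{theorem}

For $n=2$ this is the optimal bound $23$. The proofs in \cite{Guan} and \cite{FM} rely on Riemann--Roch and on Salamon's relation, whereas ours uses no index theorem. We do not expect the bound to be optimal for $n\geq 3$, and its interest lies mainly in the singular case.

\subsection*{Applications}

Theorem \ref{thm:main} is equivalent to an inequality of Miyaoka--Yau type.

\begin{theorem}\label{thm:c4}
In the situation of Theorem \ref{thm:main},
\[
2(N-2)\int_X c_4\,\omega^{2n-4}\ \leq\ (N-7)\int_X c_2^2\,\omega^{2n-4}.
\]
In particular, $23\,c_4\leq 9\,c_2^2$ in dimension $4$.
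\end{theorem}

On a fourfold of $\mathrm{K}3^{[2]}$-type, equality forces a quadratic relation on the Atiyah class, and this relation can be restricted to subvarieties. Let $q$ be the Beauville--Bogomolov form, and let $H^2_{\mathrm{tr}}(X,\QQ)$ be the smallest rational subspace of $H^2(X,\QQ)$ whose complexification contains $\sigma$.

\begin{theorem}\label{thm:surfaces}
Let $X$ be a manifold of $\mathrm{K}3^{[2]}$-type. Let $S\subset X$ be a smooth compact surface on which $\sigma$ vanishes nowhere. Then
\[
\int_S\alpha\beta=\frac{[S]^2}{6}\,q(\alpha,\beta)\qquad\text{for all } \alpha\in H^2_{\mathrm{tr}}(X,\QQ),\ \beta\in H^2(X,\QQ).
\]
\end{theorem}

The surface is not assumed to be trianalytic, nor to be fixed by an automorphism. If $X$ is projective, any surface defines a Hodge endomorphism of $H^2_{\mathrm{tr}}(X,\QQ)$. The theorem says that for smooth symplectic surfaces this endomorphism is a rational number, so that such surfaces never account for real multiplication.

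We point out that we obtain no new case of the Hodge conjecture. In particular, the algebraicity of the Kuga--Satake correspondence for a general K3 surface, which is the main problem behind \cite{Flo}, is left open here.

\subsection*{Overview of the contents}

Following Rozansky--Witten \cite{RW} and Kapranov \cite{Kap}, we view the curvature as a $(0,1)$-form $R$ with values in $\Sym^3\Omega^1_X$. Contracting two copies of $R$ along one, two or three indices gives $(0,2)$-forms $B$, $C$ and $\Theta$. The form $C$ represents $c_2$. The full contraction of $B$ with itself is the opposite of that of $C$ with itself: both are given by the graph called $\Theta_2$ in \cite{HS}, \cite{Saw}. Our main point is to apply the Hodge--Riemann relations to the trace-free part of $B$, which takes values in a tensor bundle that is not a bundle of forms. The Hodge theory needed for this goes back to Verbitsky \cite{Ver}.

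Section \ref{sec:HR} contains the Hodge--Riemann relations, and Section \ref{sec:curvature} applies them to the curvature. Theorems \ref{thm:main}, \ref{thm:betti} and \ref{thm:c4} are proven in Section \ref{sec:chern}, and Theorem \ref{thm:surfaces} in Section \ref{sec:surfaces}.

\section{Hodge--Riemann relations for tensor bundles}\label{sec:HR}

Unless otherwise stated, $X$ is a primitive symplectic orbifold of dimension $2n\geq 4$ with full holonomy. Hodge theory and the Calabi--Yau theorem hold on compact K\"ahler orbifolds, see \cite{Cam}, and local computations are performed in orbifold charts.

We fix a metric with restricted holonomy $\Sp(n)$. It is Ricci-flat, so $\sigma$ is parallel. After rescaling $\sigma$ we have complex structures $I,J,K$ with $\sigma=\omega_J+\sqrt{-1}\,\omega_K$, where $I$ is the given one. The unit quaternions $\SU(2)$ act on differential forms.

\subsection{Notation}\label{subsec:notation}
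Write $\sigma=\frac12\sigma_{ab}\,dz^a\wedge dz^b$, and define $\sigma^{ab}$ by $\sigma^{ab}\sigma_{cb}=\delta^a_c$. Repeated indices are summed. For tensors $P,Q$ in $(\Omega_X^1)^{\otimes k}$ with $k$ even, we have the symmetric bilinear pairing
\[
\langle P,Q\rangle=\sigma^{a_1b_1}\cdots\sigma^{a_kb_k}P_{a_1\dots a_k}Q_{b_1\dots b_k}.
\]
For a skew-symmetric tensor $A_{ab}$ we set $\tr A=\sigma^{ab}A_{ab}$ and $\underline{A}=\frac12A_{ab}\,dz^a\wedge dz^b$. Thus $\tr\sigma=\langle\sigma,\sigma\rangle=2n$. We have
\begin{equation}\label{eq:wedge}
\underline{A}\wedge\sigma^{n-1}=\frac{\tr A}{2n}\,\sigma^n,\qquad
\underline{A}^2\wedge\sigma^{n-2}=\frac{(\tr A)^2-2\langle A,A\rangle}{4n(n-1)}\,\sigma^n.
\end{equation}
Indeed, it is enough to check this for general $A$, which in a suitable Darboux frame is $\sum\lambda_i\,dz^i\wedge dz^{n+i}$. Then $\tr A=2\sum\lambda_i$ and $\langle A,A\rangle=2\sum\lambda_i^2$.

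We use the same notation for tensors whose coefficients are $(0,2)$-forms. Such forms commute, so polynomial identities like \eqref{eq:wedge} remain valid. For a $\bar\partial$-closed $(0,4)$-form $\eta$ we set
\[
\ell(\eta)=\int_X\eta\wedge\sigma^n\wedge\bsig^{n-2}\Big/\int_X(\sigma\bsig)^n .
\]
This depends only on the Dolbeault class of $\eta$, and $\ell(\bsig^2)=1$.

\subsection{The real structure}
For a complex covariant tensor $P$ on $X$, let $\tau(P)=\overline{J^*P}$, where $J$ acts on all arguments. Both $J^*$ and conjugation exchange the types $(1,0)$ and $(0,1)$. Hence $\tau$ is a parallel antilinear isometry of each bundle $\Lambda^{0,p}\otimes(\Omega^1_X)^{\otimes k}$, with $\tau^2=(-1)^{p+k}$. We say that $P$ is \emph{$\tau$-real} if $\tau(P)=P$.

The forms $\sigma$ and $\bsig$ are $\tau$-real, and so is any real $\SU(2)$-invariant form. Products of $\tau$-real tensors and their contractions with $\sigma^{ab}$ are again $\tau$-real.

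On $\Omega^1_X$, the form $\sigma^{ab}v_a\tau(w)_b$ is a non-zero real multiple of the Hermitian metric. Therefore, for $k$ even and $P$ a non-zero $\tau$-real element of a fibre of $(\Omega^1_X)^{\otimes k}$, we have $\langle P,P\rangle>0$. The same holds for the pairing on $\Lambda^{0,2}$ defined by $\bsig$.

Let now $k$ be even, and let $V\subset(\Omega^1_X)^{\otimes k}$ be a $\tau$-stable subbundle associated with a subrepresentation of $\Sp(n)$.

\begin{lemma}\label{lem:laplacian}
The $\bar\partial$-Laplacian on $\Lambda^{0,\bullet}\otimes V$ commutes with $\tau$, and with the contraction $\Lambda^{0,2}\otimes V\to V$ defined by $\bsig$. Harmonic sections of $V$ are parallel.
\end{lemma}

\begin{proof}
The canonical bundle has the parallel section $\sigma^n$. Hence $\Lambda^{0,\bullet}$ is the spinor bundle, and $\sqrt2(\bar\partial+\bar\partial^*)$ is the Dirac operator twisted by $V$.

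At each point the Riemann tensor lies in $\Sym^2\mathfrak{sp}(n)$. So the curvature of $V$ can be written as $\sum_i\xi_i\otimes\zeta_i$, with $\xi_i$ and $\zeta_i$ in the real Lie algebra $\mathfrak{sp}(n)$; here $\xi_i$ is viewed as a $2$-form and $\zeta_i$ as an endomorphism of $V$. An element of $\mathfrak{su}(2n)$ acts on $\Lambda^{0,\bullet}$ by Clifford multiplication as a fixed real multiple of its natural action. As the scalar curvature vanishes, the Lichnerowicz formula \cite[Theorem II.8.17]{LM} reads
\[
2\Delta_{\bar\partial}=\nabla^*\nabla+c\sum_i\xi_i\otimes\zeta_i,\qquad c\in\RR,
\]
where $\xi_i$ and $\zeta_i$ now act naturally on $\Lambda^{0,\bullet}$ and on $V$.

The map $\tau$ and the contraction are parallel, and they commute with the action of $\mathfrak{sp}(n)$ on each of the two factors. This gives the first assertion. On $\Lambda^{0,0}$ the $\xi_i$ act as zero, which gives the second.
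\end{proof}

\begin{proposition}\label{prop:HR}
Assume that the representation defining $V$ has no non-zero invariant vector. Let $\beta$ be a $\bar\partial$-closed and $\tau$-real $(0,2)$-form with values in $V$. Then $\ell\langle\beta,\beta\rangle$ is real and
\[
\ell\langle\beta,\beta\rangle\leq 0,
\]
with equality if and only if the class of $\beta$ in $H^2(X,V)$ is zero.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:laplacian} the harmonic projection of $\beta$ is $\tau$-real, so we may assume that $\beta$ is harmonic. By the same lemma, its contraction with $\bsig$ is a parallel section of $V$. This section vanishes, because $X$ has full holonomy.

At a given point, choose a basis $v_i$ of $V$ which is $\tau$-real and orthonormal for $\langle\ ,\ \rangle$, and write $\beta=\sum\beta_i\otimes v_i$. Each $\beta_i$ is a $\tau$-real $(0,2)$-form of trace zero. The conjugate of \eqref{eq:wedge} gives
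\[
\langle\beta,\beta\rangle\wedge\bsig^{n-2}=\sum_i\beta_i^2\wedge\bsig^{n-2}=-c'\sum_i|\beta_i|^2\,\bsig^n
\]
for a constant $c'>0$. We conclude by multiplying by $\sigma^n$ and integrating.
\end{proof}

\section{The square of the curvature}\label{sec:curvature}

\subsection{Three contractions}
Let $\mathrm{Rm}$ be the curvature of the metric, and set
\[
R_{abc}=\sigma\bigl(\mathrm{Rm}(\partial_a,\partial_{\bar e})\partial_b,\partial_c\bigr)\,d\bar z^e .
\]
This is a $\bar\partial$-closed $(0,1)$-form which represents the Atiyah class of $T_X$, and it is symmetric in $a,b,c$; see \cite{RW}, \cite{Kap}. It is $\tau$-real, because $\sigma$ is $\tau$-real and $\mathrm{Rm}$ is a real tensor such that $\mathrm{Rm}(Jx,Jy)J=J\,\mathrm{Rm}(x,y)$. We define $\bar\partial$-closed and $\tau$-real $(0,2)$-forms
\[
B_{abcd}=\sigma^{ef}R_{abe}\wedge R_{cdf},\qquad C_{ac}=\sigma^{bd}B_{abcd},\qquad \Theta=\sigma^{ac}C_{ac}.
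\]
The tensor $C$ is skew-symmetric. Up to a constant, $\underline{C}$ is the trace of the square of the curvature. As the first Chern form vanishes, we get
\begin{equation}\label{eq:c2}
c_2(X)=\kappa\,[\underline{C}]
\end{equation}
for a non-zero constant $\kappa$ which depends neither on $X$ nor on $n$.

The space $H^2(X,\mathcal{O}_X)$ is spanned by $\bsig$, so $[\Theta]=\theta[\bsig]$ for some number $\theta$. It is real by Lemma \ref{lem:laplacian}. We will see in \S\ref{subsec:u} that $\theta\neq 0$.

\begin{lemma}\label{lem:crossing}
We have $\langle B,B\rangle=-\langle C,C\rangle$.
\end{lemma}

\begin{proof}
By definition,
\[
\langle B,B\rangle=\sigma^{aa'}\sigma^{bb'}\sigma^{cc'}\sigma^{dd'}\sigma^{ef}\sigma^{e'f'}\,R_{abe}\wedge R_{cdf}\wedge R_{a'b'e'}\wedge R_{c'd'f'}.
\]
Exchanging the two middle factors changes the sign. Since $R$ is symmetric, the sum then becomes $-\sigma^{ef}\sigma^{e'f'}C_{ee'}\wedge C_{ff'}$.
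\end{proof}

\subsection{Removing the traces}\label{subsec:traces}
The form $B$ takes values in the bundle $\mathcal{B}$ of tensors $P$ such that
\[
P_{abcd}=P_{bacd}=P_{cdab}.
\]
For such a tensor, $(\operatorname{Tr}P)_{ac}=\sigma^{bd}P_{abcd}$ is skew-symmetric. We let $\mathcal{B}_0\subset\mathcal{B}$ be the kernel of $\operatorname{Tr}$. Conversely, a skew-symmetric tensor $A$ defines an element $L(A)$ of $\mathcal{B}$ by
\[
L(A)_{abcd}=\sigma_{ac}A_{bd}+\sigma_{ad}A_{bc}+\sigma_{bc}A_{ad}+\sigma_{bd}A_{ac}.
\]
Contracting the four terms, we find
\begin{equation}\label{eq:L}
\operatorname{Tr}L(A)=(2n+2)A+(\tr A)\,\sigma,\qquad \langle P,L(A)\rangle=4\,\langle\operatorname{Tr}P,A\rangle .
\end{equation}

The $\Sp(n)$-invariant tensors with four indices are spanned by $\sigma_{ab}\sigma_{cd}$, $\sigma_{ac}\sigma_{bd}$ and $\sigma_{ad}\sigma_{bc}$. Those which are symmetric in $a,b$ are the multiples of $L(\sigma)$. Since $\operatorname{Tr}L(\sigma)=(4n+2)\sigma$, the representation defining $\mathcal{B}_0$ has no invariant vector. The same is true for the bundle of skew-symmetric tensors of trace zero.

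Define $C_0$ and $B_0$ by
\begin{equation}\label{eq:decomposition}
C=C_0+\frac{\Theta}{2n}\,\sigma,\qquad B=B_0+\frac{L(C_0)}{2n+2}+\frac{\Theta\,L(\sigma)}{4n(2n+1)}.
\end{equation}
These forms are $\bar\partial$-closed and $\tau$-real. We have $\tr C_0=0$, and \eqref{eq:L} shows that $B_0$ takes values in $\mathcal{B}_0$.

\begin{proposition}\label{prop:key}
The number $\ell\langle C,C\rangle$ is real, and
\[
(2n+1)(n+3)\;\ell\langle C,C\rangle\ \geq\ \theta^2 .
\]
Equality holds if and only if the class of $B_0$ in $H^2(X,\mathcal{B}_0)$ is zero.
\end{proposition}

\begin{proof}
By \eqref{eq:L}, both decompositions in \eqref{eq:decomposition} are orthogonal, and
\[
\langle C,C\rangle=\langle C_0,C_0\rangle+\frac{\Theta^2}{2n},\qquad
\langle B,B\rangle=\langle B_0,B_0\rangle+\frac{2\,\langle C_0,C_0\rangle}{n+1}+\frac{\Theta^2}{n(2n+1)}.
\]
We eliminate $\langle C_0,C_0\rangle$ and use Lemma \ref{lem:crossing}. This yields
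\[
\frac{n+3}{n+1}\,\langle C,C\rangle=\frac{\Theta^2}{(n+1)(2n+1)}-\langle B_0,B_0\rangle .
\]
Now $\ell(\Theta^2)=\theta^2$, and the statement follows from Proposition \ref{prop:HR} applied to $B_0$.
\end{proof}

\section{Chern numbers and Betti numbers}\label{sec:chern}

A primitive symplectic orbifold has a Beauville--Bogomolov form, see \cite[\S5]{BL}. This is a non-degenerate quadratic form $q$ on $H^2(X,\RR)$, positive on K\"ahler classes and on $\sigma+\bsig$, such that $\int_X\alpha^{2n}=c_X\,q(\alpha)^n$ for a constant $c_X>0$. The next lemma is well known for manifolds.

\begin{lemma}\label{lem:fujiki}
Let $\xi\in H^{4k}(X,\RR)$ be a polynomial in the Chern classes. Then $\int_X\xi\,\alpha^{2n-2k}$ is a constant multiple of $q(\alpha)^{n-k}$.
\end{lemma}

\begin{proof}
Each K\"ahler class $\omega$ contains a hyper-K\"ahler metric. It gives an action of $\SU(2)$ on the cohomology ring, which fixes the integral and the Chern classes. Being connected, this group preserves $q$.

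Let $P\subset H^2(X,\RR)$ be the plane spanned by the real and imaginary parts of $\sigma$. The group rotates $P\oplus\RR\omega$. As $h^{2,0}=1$, it acts trivially on the orthogonal complement. Identifying $\mathfrak{so}(q)$ with $\Lambda^2H^2(X,\RR)$, we see that our polynomial in $\alpha$ is annihilated by $P\wedge\omega$.

The K\"ahler classes span $P^\perp$, and $P\wedge P^\perp$ generates the Lie algebra $\mathfrak{so}(q)$. Hence the polynomial is invariant under $\mathfrak{so}(q)$, and so it is a multiple of a power of $q$.
\end{proof}

\subsection{The invariant $u$}\label{subsec:u}
Set $a_k=\int_Xc_2^k\,(\sigma\bsig)^{n-k}$. From \eqref{eq:wedge} and \eqref{eq:c2} we obtain
\begin{equation}\label{eq:ak}
\frac{a_1}{a_0}=\frac{\kappa\theta}{2n},\qquad \frac{a_2}{a_0}=\kappa^2\,\frac{\theta^2-2\,\ell\langle C,C\rangle}{4n(n-1)} .
\end{equation}
For a Ricci-flat metric, $\int_Xc_2\,\omega^{2n-2}$ is a positive multiple of the squared $L^2$-norm of the curvature. By Lemma \ref{lem:fujiki} it follows that $a_1\neq0$, and hence $\theta\neq 0$. We define
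\[
u(X)=\ell\langle C,C\rangle/\theta^2 .
\]
Proposition \ref{prop:key} says that $u(X)\geq 1/N$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:fujiki}, the ratio
\[
\mu(X)=\Bigl(\int_Xc_2^2\,\alpha^{2n-4}\Bigr)\Bigl(\int_X\alpha^{2n}\Bigr)\Big/\Bigl(\int_Xc_2\,\alpha^{2n-2}\Bigr)^2
\]
is the same for all $\alpha$ with $q(\alpha)\neq0$. We take $\alpha=\sigma+\bsig$, for which $\int_Xc_2^k\,\alpha^{2n-2k}=\binom{2n-2k}{n-k}a_k$. Using \eqref{eq:ak} we get
\begin{equation}\label{eq:mu}
\mu(X)=\frac{(2n-1)(n-1)}{(2n-3)\,n}\cdot\frac{a_0a_2}{a_1^2}=\frac{2n-1}{2n-3}\,\bigl(1-2u(X)\bigr).
\end{equation}
The inequality follows from $u(X)\geq1/N$.

If $X$ is of $\mathrm{K}3^{[2]}$-type, then by \cite{OG}
\begin{equation}\label{eq:K32}
\int_X\alpha^4=3q(\alpha)^2,\qquad\int_Xc_2\,\alpha^2=30\,q(\alpha),\qquad c_2^2=828,\qquad c_4=324.
\end{equation}
Hence $\mu(X)=3\cdot\frac{23}{25}$, and $u(X)=\frac1{25}=\frac1N$.
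\end{proof}

\begin{remark}
The assumption on the holonomy cannot be dropped. The symmetric square of a K3 surface is a primitive symplectic orbifold for which the ratio $\mu$ equals $3$.
\end{remark}

The opposite inequality is due to Guan \cite{Guan}; see also \cite{BS}. We include a proof in our setting.

\begin{proposition}\label{prop:guan}
We have $u(X)\leq 1/(b_2(X)+2n-2)$.
\end{proposition}

\begin{proof}
Write $b=b_2(X)$. Let $\gamma\in H^4(X,\RR)$ be the image of the dual form of $q$, and let $D$ be the Laplace operator of $q$ on polynomial functions of $\alpha\in H^2(X,\RR)$. For any class $\xi$ we have
\[
D\int_X\xi\,\alpha^m=m(m-1)\int_X\xi\,\gamma\,\alpha^{m-2},\qquad D(q^k)=2k(b+2k-2)\,q^{k-1}.
\]
It follows that
\begin{align*}
\int_X\gamma\,\alpha^{2n-2}&=c_X\,\frac{b+2n-2}{2n-1}\,q(\alpha)^{n-1},\\
\int_X\gamma^2\alpha^{2n-4}&=c_X\,\frac{(b+2n-2)(b+2n-4)}{(2n-1)(2n-3)}\,q(\alpha)^{n-2}.
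\end{align*}
By Lemma \ref{lem:fujiki} we can write $c_2=\lambda\gamma+\eta$, with $\lambda\in\RR$ and $\int_X\eta\,\alpha^{2n-2}=0$ for all $\alpha$. Applying $D$, we also get $\int_X\eta\,\gamma\,\alpha^{2n-4}=0$.

We claim that $\int_X\eta^2(\sigma\bsig)^{n-2}\geq0$. Represent $c_2$ by its Chern form, and $\gamma$ by the corresponding quadratic expression in harmonic $2$-forms. Then $\eta$ is represented by a closed real $\SU(2)$-invariant form. Such a form has type $(2,2)$, so it equals $\underline{A}$ for a $\bar\partial$-closed and $\tau$-real $(0,2)$-form $A$ with skew-symmetric values. Since $\int_X\eta\,(\sigma\bsig)^{n-1}=0$, the class of $\tr A$ is zero by \eqref{eq:wedge}. We may therefore replace $A$ by its trace-free part. Then \eqref{eq:wedge} and Proposition \ref{prop:HR} give
\[
\int_X\eta^2(\sigma\bsig)^{n-2}=-\frac{a_0\,\ell\langle A,A\rangle}{2n(n-1)}\geq0 ,
\]
as claimed.

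Computing $\mu(X)$ with $\alpha=\sigma+\bsig$, we conclude that
\[
\mu(X)\geq\frac{2n-1}{2n-3}\cdot\frac{b+2n-4}{b+2n-2}.
\]
By \eqref{eq:mu}, this is the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
If $X$ has full holonomy, Propositions \ref{prop:key} and \ref{prop:guan} give
\[
b_2(X)+2n-2\leq(2n+1)(n+3),
\]
which is the required bound.

In general we use Campana's decomposition theorem \cite{Cam}. It gives a finite Galois orbifold cover
\[
T\times X_1\times\dots\times X_r\longrightarrow X,
\]
where $T$ is a complex torus and the $X_i$ are simply connected orbifolds with holonomy $\Sp(n_i)$. There are no other factors since $X$ is symplectic. The Galois group $\Gamma$ acts by isometries, so it preserves the flat factor and permutes the others. Thus $H^2(X)$ is the direct sum of $H^2(T)^\Gamma$ and $\bigl(\bigoplus_iH^2(X_i)\bigr)^\Gamma$.

A non-trivial torus contributes at least $1$ to $h^{2,0}(X)=1$, and so does each orbit of $\Gamma$ on the set of the $X_i$. Hence there are two cases.

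In the first case, $T$ is a point and $\Gamma$ permutes the $X_i$ transitively. Then $b_2(X)\leq b_2(X_1)$. If $n_1\geq2$ we apply the bound already proven to $X_1$. If $n_1=1$, the minimal resolution of $X_1$ is a K3 surface, and $b_2(X_1)\leq22$.

In the second case, $X=T/\Gamma$. Let $E=H^{1,0}(T)$, a symplectic representation of $\Gamma$. We have $H^1(T,\CC)\cong E\oplus E$ and $\dim(\Lambda^2E)^\Gamma=1$. Therefore $b_2(X)=2+\dim\operatorname{End}_\Gamma(E)$. Moreover $E$ is not an orthogonal sum of two non-zero subrepresentations. So $E$ is either irreducible or the sum of an irreducible representation and its dual, and $b_2(X)\leq6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:c4}]
We first show that, with $u=u(X)$,
\begin{equation}\label{eq:wheel}
\int_X(c_2^2-2c_4)\,\omega^{2n-4}=\frac{5u}{1-2u}\int_Xc_2^2\,\omega^{2n-4}.
\end{equation}
This is a relation of Hitchin--Sawon \cite{HS}, and we check that it holds for orbifolds. Note that $u\leq\frac15$ by Proposition \ref{prop:guan}, so the integral on the right is positive by \eqref{eq:mu}.

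The class $\ch_4=(c_2^2-2c_4)/12$ is represented by a universal multiple of the trace of the fourth power of the curvature. As in \eqref{eq:wedge}, the product of a $(4,0)$-form with $\sigma^{n-2}$ is a universal multiple of $\sigma^n/n(n-1)$ times the alternating sum of its three complete contractions. In our case two of these contractions pair adjacent copies of $R$, and they are equal to $\pm\langle C,C\rangle$. The third is $\pm\langle B,B'\rangle$, where $B'_{abcd}=B_{acbd}$.

By the Bianchi identity, $B_{abcd}+B_{acbd}+B_{adbc}$ is a constant multiple of $\bar\partial$ applied to the $(1,0)$-covariant derivative of $R$; see \cite{RW}, \cite{Kap}. This is a local identity, so it holds on orbifolds. Pairing it with $B$ gives
\[
\ell\langle B,B'\rangle=-\tfrac12\,\ell\langle B,B\rangle=\tfrac12\,\ell\langle C,C\rangle .
\]
Together with \eqref{eq:ak} and Lemma \ref{lem:fujiki}, this proves \eqref{eq:wheel} with the factor $5$ replaced by some constant independent of $X$ and $n$. By \eqref{eq:K32} this constant is $23\cdot180/828=5$.

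We can rewrite \eqref{eq:wheel} as
\[
\int_Xc_4\,\omega^{2n-4}=\frac{1-7u}{2(1-2u)}\int_Xc_2^2\,\omega^{2n-4}.
\]
The coefficient is a decreasing function of $u<\frac12$, and $u\geq1/N$.
\end{proof}

\section{Symplectic surfaces in fourfolds of $\mathrm{K}3^{[2]}$-type}\label{sec:surfaces}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
We scale the metric so that $q(\sigma,\bsig)=1$. By \eqref{eq:K32} we then have $a_0=2$ and $a_1=30$, and \eqref{eq:ak} gives $\kappa\theta=60$.

Since $u(X)=1/N$, the class of $B_0$ vanishes by Proposition \ref{prop:key}. So \eqref{eq:decomposition} with $n=2$ gives the following equality of Dolbeault classes:
\begin{equation}\label{eq:relation}
B=L(A),\qquad\text{where}\quad A=\frac{C}{6}-\frac{\Theta}{60}\,\sigma .
\end{equation}

We pull back this equality to $S$ and restrict all four indices to $T_S$. As $\sigma$ is non-degenerate on $S$, we have a holomorphic $\sigma$-orthogonal splitting $T_X|_S=T_S\oplus N_S$. The Atiyah class is compatible with pull-backs and direct sums. Hence, when two indices of the class of $R$ are tangent to $S$, its component with third index in $N_S$ is zero. Its component with third index in $T_S$ is the corresponding class $R_S$ of $(S,\sigma|_S)$. Therefore $B$ restricts to the class $B_S$ built from $R_S$.

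We now take both traces on $S$. By \eqref{eq:L} with $n=1$, we have $\tr\operatorname{Tr}L(A)=6\tr A$ on a surface. So \eqref{eq:relation} becomes
\[
\Theta_S=\tr_S(C|_S)-\tfrac15\,\Theta|_S\qquad\text{in } H^2(S,\mathcal{O}_S).
\]
We multiply by $\kappa\sigma/2$ and integrate over $S$. Formula \eqref{eq:c2} only involves the Atiyah class, so it applies to both $S$ and $X$. Together with the first identity in \eqref{eq:wedge}, it gives
\[
\int_Sc_2(S)=\int_Sc_2(X)-\frac{\kappa\theta}{10}\int_S\sigma\bsig .
\]
Since $c_1(S)=0$, we have $\int_Sc_2(X)-\int_Sc_2(S)=\int_Sc_2(N_S)=[S]^2$. We conclude that
\[
[S]^2=6\int_S\sigma\bsig .
\]

Consider the rational bilinear form $\int_S\alpha\beta-\frac16[S]^2\,q(\alpha,\beta)$ on $H^2(X,\QQ)$. We have just shown that it vanishes on the pair $(\sigma,\bsig)$. For reasons of type it also vanishes on $(\sigma,\beta)$ for any $\beta\in H^{2,0}\oplus H^{1,1}$. Its kernel is thus a rational subspace whose complexification contains $\sigma$, and so it contains $H^2_{\mathrm{tr}}(X,\QQ)$.
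\end{proof}

\begin{remark}
The constant can be checked on an example. Let $X$ be the variety of lines on a smooth cubic fourfold $f(x_0,x_1,x_2)+g(x_3,x_4,x_5)=0$. Let $S\subset X$ be the abelian surface of lines joining the two plane cubics $f=0$ and $g=0$. The Pl\"ucker class $h$ satisfies $q(h)=6$ and $\int_Sh^2=18$. The tautological bundle $U$ has $\int_Sc_2(U)=9$, and $c_2(X)=5h^2-8c_2(U)$. Hence $[S]^2=\int_Sc_2(X)=18$, and the multiplier $[S]^2/6=3$ agrees with the ratio $\int_Sh^2/q(h)$.
\end{remark}

\end{document}
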